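# Mod-Gaussian convergence and Fisher–Hartwig asymptotics for the Gaussian β-ensemble at every β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dal Borgo, Hovhannisyan and Rouault proved mod-Gaussian convergence for the log-determinant of the GUE and left the Gaussian β-ensemble open. We prove it for every β > 0, jointly at any finite number of bulk energies, on the maximal domain Re z > −1, with an explicit limiting function. This follows from a Fisher–Hartwig formula with complex root exponents, real jumps and a smooth background.

## 1. Introduction

Fix $\beta>0$. The Gaussian β-ensemble (GβE) is the law on $\mathbb R^N$ with density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\,\exp\Big(-\frac{\beta N}4\sum_j\lambda_j^2\Big).$$
Let $\mu$ be the semicircle law, with density $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$. Put $\nu=\sum_j\delta_{\lambda_j}-N\mu$ and $\nu(h)=\int h\,d\nu$. The circular ensemble (CβE) has density proportional to $\prod_{i<j}|u_i-u_j|^\beta$, where $u_j=e^{i\theta_j}$.

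### Previous results

Dal Borgo, Hovhannisyan and Rouault [DHR] proved mod-Gaussian convergence of $\sum_j\log|\lambda_j|$ for $\beta=2$, and of analogous statistics in the Laguerre, Jacobi, Gram and circular ensembles. Their method, extended in [EK], needs a Mellin transform that is a product of Gamma functions. They state that they could not treat the GβE for general β. To my knowledge, the best results available are these.

* For $\beta=2$, Fisher–Hartwig asymptotics on the line are known [Kr, BWW, Ch]. Related results for $\beta=1,4$ are in [Ki].
* For the CβE, Chhaibi, Méliot, Najnudel and Nikeghbali [CMNN] recently proved Fisher–Hartwig formulas conjectured by Forrester and Frankel [FF]. Their proof uses independent Verblunsky coefficients.
* For the GβE with general β, central limit theorems are known [Du, ABZ, BMP]. Lambert and Paquette [LP] describe the characteristic polynomial in law up to vanishing errors. They conjecture that its normalised Mellin transform converges in the bulk, with the same constant as for the CβE.
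* For the GβE with general β, the absolute moments at one bulk point are known with their constant for even integer exponents [DL, SF]. Shen and Forrester [SF] expect the formula to extend to $\operatorname{Re}z>-1$ for rational β.

We settle the case left open in [DHR] and prove the limit predicted in [LP, SF], in a multi-point form.

### New results

Put $\gamma=\frac1\beta-\frac12$ and $\hat h_n=\frac2\pi\int_0^\pi h(2\cos\theta)\cos n\theta\,d\theta$. Define
$$\mathcal M(h)=\gamma\sum_{n\ge1}\hat h_{2n},\qquad \mathcal C(h,g)=\frac1{2\beta}\sum_{n\ge1}n\hat h_n\hat g_n,\qquad \mathcal G_0(h)=\mathcal M(h)+\tfrac12\mathcal C(h,h).$$
For $\operatorname{Re}z>-1$ and $y\in\mathbb R$, put
$$a=\frac{z-iy}2,\qquad b=\frac{z+iy}2,\qquad \kappa=\frac{2ab}\beta=\frac{z^2+y^2}{2\beta},$$
$$C_\beta(z,y)=\lim_{N\to\infty}N^{-\kappa}\prod_{j=0}^{N-1}\frac{\Gamma(1+\frac{\beta j}2)\,\Gamma(1+z+\frac{\beta j}2)}{\Gamma(1+a+\frac{\beta j}2)\,\Gamma(1+b+\frac{\beta j}2)}.\tag{1}$$
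The $j$th factor is $1+\kappa/j+O(j^{-2})$. So the limit exists, is nonzero, and is holomorphic in $z$.

**Theorem 1.** Let $\beta>0$ and $f\in C_c^\infty(\mathbb R;\mathbb C)$. Let $E_1,\dots,E_m\in(-2,2)$ be distinct, $\operatorname{Re}z_k>-1$ and $y_k\in\mathbb R$. Put
$$q_k(x)=z_k\log|x-E_k|+\pi y_k\mathbf 1_{x>E_k},\qquad r_k=\sqrt{4-E_k^2}.$$
Then, as $N\to\infty$, locally uniformly in $(E,z,y)$,
$$\begin{aligned}\mathbb E\,e^{\nu(f+\sum_kq_k)}\sim{}&\exp\Big(\mathcal G_0(f)+\sum_k\mathcal C(f,q_k)+\sum_{j<k}\mathcal C(q_j,q_k)\Big)\\&\times\prod_{k}C_\beta(z_k,y_k)\,N^{\frac{z_k^2+y_k^2}{2\beta}}\,r_k^{\frac{z_k^2+3y_k^2}{2\beta}+\gamma z_k}\,e^{y_k(\gamma-z_k/\beta)\arcsin(E_k/2)}.\end{aligned}$$

**Corollary 2.** Let $X_N(E)=\sum_j\log|E-\lambda_j|-N(\frac{E^2}4-\frac12)$ and $t_N=\beta^{-1}\log N$. Locally uniformly on $\{\operatorname{Re}z_k>-1\}$,
$$e^{-\frac{t_N}2\sum_k z_k^2}\,\mathbb E\,e^{\sum_k z_kX_N(E_k)}\longrightarrow\mathcal F(z)=\prod_kC_\beta(z_k,0)\,r_k^{\frac{z_k^2}{2\beta}+\gamma z_k}\prod_{j<k}|E_j-E_k|^{-z_jz_k/\beta}.$$
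For $m=1$ and $X_N=X_N(E_1)$, it follows that:

1. $\mathbb P(X_N\ge xt_N)\sim\mathcal F(x)e^{-t_Nx^2/2}/(|x|\sqrt{2\pi t_N})$ for $x>0$. The same formula holds for $\mathbb P(X_N\le xt_N)$ when $-1<x<0$.
2. The Kolmogorov distance from $X_N/\sqrt{t_N}$ to $\mathcal N(0,1)$ is $O((\log N)^{-1/2})$.
3. $\sqrt{2\pi t_N}\,\mathbb P(X_N\in I)\to|I|$ for every bounded interval $I$.

Up to normalisation, the mod-Gaussian theorem for the GUE in [DHR] is the case $\beta=2$, $m=1$, $E_1=0$. The domain is maximal, since the expectation is infinite at $z_k=-1$. We do not obtain a rate in Theorem 1.

### Quoted results

The proof of Theorem 1 uses four known facts.

* **(J)** If $g$ is real and smooth with bounded derivative, then $\mathbb Ee^{\nu(g)}\to e^{\mathcal G_0(g)}$ [Jo].
* **(S)** If $e_N\to E\in(-2,2)$, then $\sum_j\delta_{N(\lambda_j-e_N)}$ converges in law to the stationary process $\mathrm{Sine}_\beta$, scaled to intensity $\rho(E)$ [VV1]. For the CβE, with $\theta_j\in(-\pi,\pi]$, the process $\sum_j\delta_{N\theta_j}$ converges to $\mathrm{Sine}_\beta$ with intensity $1/2\pi$ [KS, Na, VV2].
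* **(E)** $\mathrm{Sine}_\beta$ is ergodic under translations. Indeed, it is the unique minimiser of an affine functional on stationary point processes [EHL], hence an extreme point. It is even tail trivial [AS].
* **(M)** For the CβE, $\mathbb E\prod_j(1-\bar u_j)^a(1-u_j)^b$ equals the finite product in (1). This is Morris's integral [FW].

The plan is to screen each singularity at a scale $\eta$ and to vary $\eta$ from $L/N$ to $1$. Loop equations, used as in [Jo, BG], give a differential equation in $\eta$ with an integrable error. At $\eta=L/N$ the expectation converges to a $\mathrm{Sine}_\beta$ expectation, which we evaluate on the circle.

**Conventions.** $N$ is large. Constants are independent of $N$ and of the scales $\eta,L$, and are locally uniform in $(E,z,y)$. A family of random variables $\zeta$ is *subgaussian* if $\|\zeta\|_n\le C\sqrt n$ for all $n\geq1$, uniformly over the family. We write $H[w,u]=(H(w)-H(u))/(w-u)$.

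## 2. Loop equations and local laws

For $w\notin\mathbb R$, let $\ell_w(x)=\log(w-x)$ (principal branch) and $\psi_w(x)=1/(w-x)$. Put
$$s(w)=\mu(\psi_w),\qquad Y(w)=\nu(\psi_w),\qquad S=Ns+Y,\qquad R=1/s-s=\sqrt{w^2-4}.$$
Then $s+1/s=w$, $|s|<1$, and $s(2\cos\theta\pm i0)=e^{\mp i\theta}$. The $n$th cosine coefficient of $\ell_w$ is $-2s(w)^n/n$. Hence
$$\mathcal M(\ell_w)=\gamma\log(1-s(w)^2),\qquad \mathcal C(\ell_w,\ell_u)=-\tfrac2\beta\log(1-s(w)s(u)).\tag2$$
These formulas extend to boundary values whenever they are finite. We have $s'=-s/R$, $s[w,u]=-s(w)s(u)/(1-s(w)s(u))$ and $|\operatorname{Im}w|\le2(1-|s|)/|s|$. Therefore
$$\mathcal M(\psi_w)=-\frac{2\gamma s'(w)}{R(w)},\qquad \mathcal C(\psi_w,\ell_u)=\frac{2\,s[w,u]}{\beta R(w)},\qquad |s[w,u]|\le\frac2{|\operatorname{Im}w|}.\tag3$$

Call $p$ *admissible* if it is a finite linear combination of functions $\ell_u$, $u\notin\mathbb R$, plus an integral $\int\psi_u\,d\sigma(u)$. Here $\sigma$ is a compactly supported complex measure with $\int|\operatorname{Im}u|^{-j}d|\sigma|<\infty$ for all $j\geq0$. Every $f\in C_c^\infty$ is admissible, by the Helffer–Sjöstrand formula. For admissible $p$, (3) gives $\mathcal C(\psi_w,p)=2\mu(\psi_wp')/(\beta R(w))$.

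Let $a_k,b_k,\kappa_k$ correspond to $(z_k,y_k)$. For $\operatorname{Im}w\ge0$, taking boundary values from above, set
$$q_{k,w}=a_k\ell_w+b_k\overline{\ell_w}=z_k\operatorname{Re}\ell_w+y_k\operatorname{Im}\ell_w.$$
Thus $q_{k,E_k}=q_k$. Put $\nabla_w=\sum_j\psi_w(\lambda_j)\partial_{\lambda_j}$. For real $e$, define a linear functional on the span of the $\psi_w$ by
$$v_e(\psi_w)=\frac2{\beta R(w)(w-e)}.$$
It is real on real functions.

**Lemma 3.** Let $P(\lambda)$ be smooth and bounded, with bounded derivatives. With $Y,R,S$ evaluated at $w\notin\mathbb R$,
$$\mathbb E\big[(Y^2-NRY-2\gamma S')P\big]=-\tfrac2\beta\,\mathbb E\,\nabla_wP.\tag4$$
More generally, let $h=p+\sum_kq_{k,e_k}$, with $p$ admissible and $e_k\in(-2,2)$ distinct. Then $\langle P\rangle=\mathbb E[Pe^{\nu(h)}]$ is smooth in $e$. With $D_k=N^{-1}\partial_{e_k}$,
$$\langle Y(w)P\rangle=B(w)\langle P\rangle-\sum_kv_{e_k}(\psi_w)D_k\langle P\rangle+\frac{\big\langle\frac2\beta\nabla_wP+\mathcal R(w)P\big\rangle}{NR(w)},\tag5$$
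where
$$B(w)=\mathcal M(\psi_w)+\mathcal C(\psi_w,h),\qquad \mathcal R=Y^2-2\gamma Y'+\frac2\beta\sum_k\frac{z_kY}{w-e_k}+\frac2\beta\nu(\psi_wp').$$

*Proof.* Let $\psi$ be real, smooth and bounded, with bounded derivative. Move each $e_k$ to $e_k+t\psi(e_k)$, and substitute $\lambda_j\mapsto\lambda_j+t\psi(\lambda_j)$ in the integral. For small $t$ the indicators $\mathbf 1_{\lambda_j>e_k}$ are unchanged. Each distance $|x-x'|$ is multiplied by $1+t\psi[x,x']$, which is smooth in $t$. Doing this with $m$ bump functions at once proves smoothness in $e$.

Differentiating at $t=0$ gives
$$\sum_k\psi(e_k)\partial_{e_k}\langle P\rangle=\Big\langle\sum_j\psi(\lambda_j)\partial_{\lambda_j}P+(I_1+I_2)P\Big\rangle,$$
where
$$I_1=\sum_j\psi'(\lambda_j)+\frac\beta2\sum_{i\ne j}\psi[\lambda_i,\lambda_j]-\frac{\beta N}2\sum_j\lambda_j\psi(\lambda_j),$$
$$I_2=\sum_j(\psi p')(\lambda_j)+\sum_k\Big(z_k\sum_j\psi[\lambda_j,e_k]-N\psi(e_k)\,\partial_{e_k}\mu(q_{k,e_k})\Big).$$
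By linearity we may take $\psi=\psi_w$. Use $\psi_w[x,x']=\psi_w(x)\psi_w(x')$, the identity $\partial_e\mu(q_{k,e})=a_ks(e+i0)+b_ks(e-i0)$, and (3). This gives
$$I_1=\tfrac\beta2(Y^2-NRY-2\gamma S'),\qquad I_2=\nu(\psi_wp')+\sum_k\frac{z_kY}{w-e_k}+\tfrac\beta2NR\,\mathcal C(\psi_w,h).$$
This proves (5), and $h=0$ gives (4). ∎

For the CβE, let $T(w)=\sum_j(u_j-w)^{-1}$ and $U=(wT)'$. The same substitution, with $u\partial_u=-i\partial_\theta$, gives
$$\mathbb E\sum_j\phi(u_j)u_j\partial_{u_j}P=-\mathbb E\Big[P\Big(\sum_ju_j\phi'(u_j)+\frac\beta4\sum_{i\ne j}(u_i+u_j)\phi[u_i,u_j]\Big)\Big].$$
Take $\phi(u)=(u-t)^{-1}+c$, with $0\le t<1$ and any constant $c$. With $T,U$ evaluated at $t$, this becomes
$$\mathbb E\big[(T(N+tT)+2\gamma U)P\big]=\tfrac2\beta\,\mathbb E\sum_j\phi(u_j)u_j\partial_{u_j}P.\tag6$$

The next proof is a short version of the moment method of [BMP].

**Lemma 4.** Let $n_w=N|\operatorname{Im}w|\,|\operatorname{Im}(1/s(w))|$. The following families are subgaussian:
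$$\frac{|\operatorname{Im}w|\,Y(w)}{1+1/n_w}\quad(w\notin\mathbb R),\qquad (1-|w|)T(w)\quad(|w|<1).$$

*Proof.* Let $\eta=\operatorname{Im}w>0$ and $\zeta=\eta Y(w)$. Put
$$\Omega=-\operatorname{Im}(Y-NR)=\eta\sum_j|w-\lambda_j|^{-2}+N\operatorname{Im}(1/s)>0.$$
Then $|S'|\le\Omega/\eta$ and $\sum_j|w-\lambda_j|^{-3}\le\Omega/\eta^2$. The imaginary part of (4), with $P=Y^{n-1}\bar Y^n$, gives
$$\mathbb E\,\Omega|\zeta|^{2n}\le C\,\mathbb E\,\Omega\big(|\zeta|^{2n-1}+n|\zeta|^{2n-2}\big).$$
By Hölder's inequality for the measure $\Omega\,d\mathbb P$,
$$\mathbb E\,\Omega|\zeta|^{2n}\le(Cn)^n\,\mathbb E\,\Omega.\tag7$$
Since $|\operatorname{Im}s|\le\operatorname{Im}(1/s)$, we have $n_w\le\eta\Omega\le2n_w+|\zeta|$. Thus $\mathbb E|\zeta|^{2n}\le(Cn)^n(2+\mathbb E|\zeta|/n_w)$. The case $n=1$ yields $\mathbb E|\zeta|\le C(1+1/n_w)$, and the first claim follows.

On the circle we may take $w=t\in[0,1)$, by rotation invariance. Put $\zeta=(1-t)T$ and
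$$\Omega=N+t\operatorname{Re}T=\frac N2+\frac{1-t^2}2\sum_j|u_j-t|^{-2}.$$
The real part of (6), with $c=0$ and $P=T^{n-1}\bar T^n$, gives (7) in the same way. Now $\Omega\ge N/2$ and $\mathbb E\Omega=N$. ∎

## 3. The microscopic scale

We use two rescaled models, each with a reference density $\rho_N$.

* **(G)** For $e$ in a compact subset of $(-2,2)$, let $x_j=N(\lambda_j-e)$ and $\rho_N(x)=\rho(e+x/N)$.
* **(C)** Let $x_j=2N\tan(\theta_j/2)$ and $\rho_N(x)=[2\pi(1+x^2/4N^2)]^{-1}$.

In both, the density of $(x_j)$ is proportional to $\prod_{i<j}|x_i-x_j|^\beta e^{-\sum_j V_N(x_j)}$, with $|V_N'|\le C$ on $[-1,1]$. Let $\xi_N=\sum_j\delta_{x_j}$ and $\tilde\xi_N=\xi_N-\rho_N\,dx$. For $L\ge1$ define
$$\Lambda_L(x)=-\log(1-iL/x),\qquad Z_L=\tilde\xi_N(\Lambda_L),\qquad \dot Z_L=L\partial_LZ_L=\tilde\xi_N\Big(\frac{iL}{x-iL}\Big).$$
In (G), with $\eta=L/N$,
$$Z_L=\nu(\ell_{e+i0}-\ell_{e+i\eta}),\qquad \dot Z_L=-i\eta Y(e+i\eta).$$
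In (C), write $L=2N\frac{1-t}{1+t}$ with $|t|<1$. Then $\frac{1-\bar u}{1-t\bar u}=\frac2{1+t}(1-iL/x)^{-1}$, and the logarithm of the left side has mean zero on the circle. Hence
$$Z_L=\sum_j\big(\log(1-\bar u_j)-\log(1-t\bar u_j)\big),\qquad \dot Z_L=-\tfrac{1-t^2}2\,T(t).\tag8$$

By Lemma 4, $\dot Z_L$ is subgaussian in both models. Also $\rho_N$ and $\int\rho_N(x)(x-i)^{-1}dx$ are bounded. Consequently
$$\sum_j\frac1{x_j-i}\ \text{ is subgaussian},\qquad \mathbb E\sum_j\frac1{x_j^2+L^2}\le\frac CL.\tag9$$

**Lemma 5.** Consider (G) at $m$ points $e_k$ whose mutual distances are bounded below, or (C) with $m=1$. Let $Z_L^k$ be the variable $Z_L$ at the $k$th point, and let
$$W=\exp\Big(\Xi+\sum_k(z_k\operatorname{Re}Z_L^k+y_k\operatorname{Im}Z_L^k)\Big),$$
where $\mathbb Ee^{c\operatorname{Re}\Xi}\le C_c$ for every $c>0$. There is $\delta>0$ such that, for fixed $n$ and subgaussian $\zeta_1,\dots,\zeta_n$,
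$$\mathbb E|W|^{1+\delta}\le e^{C\log^2(2L)},\qquad \mathbb E|W\zeta_1\cdots\zeta_n|\le L^{1/2}\,\mathbb E|W|+C.\tag{10}$$

*Proof.* In (G), use the coordinates $x_j=N\lambda_j$ and centres $o_k=Ne_k$. In (C), let $o_1=0$. Call the intervals $(o_k-1,o_k+1)$ windows, and put
$$\Pi=\prod_k\prod_{j:\,|x_j-o_k|<1}|x_j-o_k|^{-1},\qquad \Sigma=\sum_k\Big|\sum_j\frac1{x_j-o_k-i}\Big|.$$
By (9), $\Sigma$ is subgaussian. Taking imaginary parts shows $\Sigma\geq\sum_{j,k}(1+(x_j-o_k)^2)^{-1}$.

We first prove $\mathbb E\Pi^t\le C_t$ for $0<t<1$. Fix $t<u<1$ and $0<\varepsilon\le\frac14$. Let $\psi(o_k+x)=\operatorname{sgn}(x)(|x|^{1-u}-|x|)$ for $|x|<1$, and $\psi=0$ off the windows. Then $|\psi|\le1$ and $\psi'\ge-1$. We substitute $x_j\mapsto x_j+\varepsilon\psi(x_j)$, an absolutely continuous increasing bijection, in the integral of the density.

The Jacobian is at least $\Pi^ue^{-C_\varepsilon\Sigma}$, and the potential changes by at most $C\Sigma$. The logarithm of the Vandermonde factor changes by $\beta\sum_{l<j}\log(1+\varepsilon\psi[x_l,x_j])$. We split this sum in two.

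* At most $C\Sigma^2$ pairs have one point in a window and the other within distance 2 of its centre. Each contributes at least $-2\varepsilon$.
* Every other contributing pair has $|x_l-x_j|\ge1$, so we may use $\log(1+x)\ge x-x^2$ for $|x|\leq\frac12$. For $x_l$ in the $k$th window and $|x_j-o_k|>2$,
$$\frac1{x_l-x_j}=-\frac1{x_j-o_k-i}+O\Big(\frac1{1+(x_j-o_k)^2}\Big).$$
The sums of $(x_l-x_j)^{-1}$ and $(x_l-x_j)^{-2}$ over these $j$ are therefore $O(\Sigma)$. Summing over the $O(\Sigma)$ points $x_l$ in the windows, these pairs contribute at least $-C\varepsilon\Sigma^2$.

Thus $\mathbb E[\Pi^ue^{-J}]\le1$, where $J=C\varepsilon\Sigma^2+C_\varepsilon\Sigma$. By Hölder's inequality,
$$\mathbb E\Pi^t\le\big(\mathbb Ee^{tJ/(u-t)}\big)^{1-t/u}.$$
This is bounded if $\varepsilon$ is small.

Next, $\Lambda_1(x)=\mathbf 1_{|x|<1}\log|x|+\frac i{x-i}+O(\frac1{1+x^2})$, and $Z_L=Z_1+\int_1^L\dot Z_l\,dl/l$. It follows that
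$$|W|\le\Pi^{t_0}\exp\big(\operatorname{Re}\Xi+\zeta\log(2L)\big)$$
with $t_0<1$ and $\zeta$ subgaussian. Hölder's inequality gives the first bound in (10).

For the second bound, split on the event $|\zeta_1\cdots\zeta_n|>L^{1/2}$. It has probability at most $Ce^{-cL^{1/n}}$. By Hölder's inequality and the first bound, it contributes $O(1)$. ∎

**Lemma 6.** In (C), and in (G) with $e\to E$, the pair $(\xi_N,Z_L)$ converges in law to $(\xi,Z_L(\xi))$. Here $\xi$ is the limit in (S), $\varrho$ is its intensity, and
$$Z_L(\xi)=\lim_{L'\to\infty}\int\Big(\Lambda_L(x)-\frac{iL}{x-iL'}\Big)(d\xi-\varrho\,dx)\quad\text{in }L^1.$$

*Proof.* Call the integrand $\Lambda_{L,L'}$. It is integrable, continuous off $0$, and $O(x^{-2})$ at infinity. Almost surely $\xi$ has no point at $0$. By (S) and the tail bound in (9), $\tilde\xi_N(\Lambda_{L,L'})$ converges in law to the displayed integral. This convergence is joint with $\xi_N$ and over finitely many $L'$.

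Moreover $Z_L-\tilde\xi_N(\Lambda_{L,L'})=(L/L')\dot Z_{L'}$ has $L^1$ norm at most $CL/L'$, uniformly in $N$. By Fatou's lemma the limiting integrals form a Cauchy family in $L^1$, and the claim follows. ∎

For $\xi$ of intensity $1/2\pi$, define
$$\Theta(L;z,y)=\mathbb E\exp\big(z\operatorname{Re}Z_L(\xi)+y\operatorname{Im}Z_L(\xi)\big).$$
By (10), this is finite and holomorphic in $z$ on $\operatorname{Re}z>-1$. By scaling, the same expectation at intensity $r/2\pi$ equals $\Theta(rL;z,y)$.

**Lemma 7.** For real $z>-1$ and real $y$, we have $(L/2)^{-\kappa}\Theta(L;z,y)\to C_\beta(z,y)$ as $L\to\infty$.

*Proof.* In (C), let $W=e^{aZ_L+b\bar Z_L}>0$, with $1\le L\le2N$. By (8) and Jensen's inequality, $\mathbb EW\ge1$.

Take $\phi(u)=\frac1{u-t}-\frac1{1-t}$. Since $\phi(1)=0$, the substitution fixes the singularity, so (6) applies to $P=W$. From (8),
$$\sum_j\phi(u_j)u_j\partial_{u_j}\log W=-aU-b\sum_j|u_j-t|^{-2}=-aU-b\,\frac{N+2t\operatorname{Re}T}{1-t^2}.$$
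By Lemma 4 and Cauchy's formula, $(1-t)T$ and $(1-t)^2U$ are subgaussian. Since $L\asymp N(1-t)$, (6) and (10) give
$$\frac{\mathbb E[WT]}{\mathbb EW}=-\frac{2b}{\beta(1-t^2)}+O\Big(\frac{L^{-1/2}}{1-t}\Big).$$
By (8), $L\partial_L\log\mathbb EW=\kappa+O(L^{-1/2})$. At $L=2N$ we have $t=0$, so $\mathbb EW$ is the product in (1), by (M). Integrating from $L$ to $2N$ gives
$$(L/2)^{-\kappa}\,\mathbb EW=(C_\beta(z,y)+o(1))\,e^{O(L^{-1/2})}.$$
Let $N\to\infty$, using Lemmas 5 and 6, and then let $L\to\infty$. ∎

The next argument is in the spirit of the Mermin–Wagner theorem.

**Lemma 8.** Let $e_k\to E_k$, with distinct limits in $(-2,2)$. Let $\xi_N^k$ be the corresponding processes in (G), and let $g$ be admissible. Then $(\xi_N^1,\dots,\xi_N^m,\nu(g))$ converges in law to a limit with independent components.

*Proof.* Each component converges, by (S) and (J). To identify the joint law it suffices to consider
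$$P=\exp\Big(i\nu(g)+i\sum_l\xi_N^l(\varphi_l)\Big),$$
with $g$ real and admissible and $\varphi_l\in C_c^\infty$ real.

Fix $k$, and let $w=e_k+i\eta$ with $1/N\ll\eta\ll1$. By (4) and Lemma 4, for any test variable $P'$,
$$R(w)\,\mathbb E[\eta Y(w)P']=\frac{2\eta}{\beta N}\mathbb E\nabla_wP'+o(\|P'\|_2).\tag{11}$$
For $\lambda$ within $O(1/N)$ of $e_l$, the factor $\eta/(w-\lambda)$ tends to $-i$ if $l=k$, and to $0$ otherwise. Also
$$\frac\eta N\sum_j|w-\lambda_j|^{-1}\le(\eta|S(w)|/N)^{1/2}\to0\quad\text{in }L^1.$$
So (11) gives
$$ir_k\,\mathbb E[\eta Y(w)P]=\tfrac2\beta\,\mathbb E[P\,\xi_N^k(\varphi_k')]+o(1).\tag{12}$$

Now let $u=e_k-i\eta'$ with $\eta\ll\eta'\ll1$. Then
$$\nabla_wY(u)=\frac{S(w)-S(u)}{(w-u)^2}-\frac{S'(u)}{w-u}$$
has $L^1$ norm $O(N/\eta'^2)$. So (11) gives $\mathbb E[\eta Y(w)\,\eta'Y(u)]\to0$.

Thus the variables $\eta_jY(e_k+i\eta_j)$, with $\eta_j=N^{-j/(n+1)}$ and $1\le j\le n$, are bounded in $L^2$ and asymptotically orthogonal. Averaging (12) over them gives
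$$\limsup_{N}\big|\mathbb E[P\,\xi_N^k(\varphi_k')]\big|\le Cn^{-1/2}$$
for every $n$. Hence this expectation tends to $0$.

Apply this to all translates of $\varphi_k$ and integrate over the translation. Every subsequential limit law is then invariant under translation of $\xi^k$ alone. Average over these translations and use (E). The factor $e^{i\xi^k(\varphi_k)}$ may then be replaced by its mean in the limit of $\mathbb EP$. This holds for each $k$, which proves independence. ∎

## 4. From the microscopic to the macroscopic scale

### 4.1 The interpolation

The terms $v_{e_k}D_k$ in (5) say that a smooth weight translates the particles near $e_k$. The jumps cause a real translation, which we follow by moving the singularities. The remaining translation is bounded but complex. We cancel it with a smooth counterterm.

Cauchy matrices are invertible. Hence there are real functions $\chi_l$ in the span of $\psi_{\pm i},\dots,\psi_{\pm mi}$, depending continuously on $E$, with $v_{E_k}(\chi_l)=\delta_{kl}$. (Solve with $\psi_i,\dots,\psi_{mi}$ and take real parts.) For $0<t\le1$ put
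$$\pi_t=\partial_t\sum_lq_{l,E_l+it},\qquad \tilde y_k=\frac{2y_k}{\beta r_k},\qquad c_k(t)=-v_{E_k}(\pi_t)-\frac{\tilde y_k}t.$$
Since $R(E_k\pm it)=\pm ir_k+O(t)$,
$$v_{E_k}(\pi_t)=\frac2{\beta t}\Big(\frac{a_k}{R(E_k+it)}+\frac{b_k}{R(E_k-it)}\Big)+O(1)=-\frac{\tilde y_k}t+O(1).$$
So $c_k$ is bounded. It is linear in $(z,y)$ with real coefficients.

For $\eta\in[1/N,1]$ and $\tau\in[-1,1]^m$, put $L=N\eta$ and
$$E_k(\eta)=E_k+\frac{\tilde y_k}N\log\eta,\qquad e_k=E_k(\eta)+\frac{\tau_k}N,\qquad w_k=E_k(\eta)+i\eta,$$
$$g_\eta=f+\sum_kq_{k,E_k+i}+\sum_k\chi_k\int_\eta^1c_k(t)\,dt,\qquad p_\eta=g_\eta-\sum_kq_{k,w_k}.$$
Finally set
$$h=p_\eta+\sum_kq_{k,e_k},\qquad W=e^{\nu(h)},\qquad \Phi(\eta,\tau)=\mathbb EW.$$
Since $p_1=f$, the expectation in Theorem 1 is $\Phi(1,0)$. Note that $D_k=\partial_{\tau_k}$. We write $\|\cdot\|$ for the supremum over $\tau$, and $\Phi^*=1+\sup_\tau\mathbb E|W|$.

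We record four properties.

**(a) Modulus.** $|W|$ is the weight $W$ for the real parameters $(\operatorname{Re}z,y,\operatorname{Re}f)$.

**(b) Integrability.** $W$ has the form in Lemma 5, with
$$\Xi=\nu(g_\eta)+\sum_k\nu(q_{k,e_k+i\eta}-q_{k,w_k}).$$
By Lemma 4, $\Xi$ differs by a subgaussian variable from a bounded linear combination of $\nu(f)$ and $\nu(\ell_{\pm i})$. So (J) gives the required exponential moments, and (10) holds.

**(c) Cancellation of translations.** We have
$$v_{e_k}(\partial_\eta p_\eta)=NE_k'(\eta)+O\big(1/(\eta L)\big).\tag{13}$$
Indeed, with primes denoting $\eta$-derivatives,
$$\partial_\eta p_\eta=-\sum_l\big(a_lw_l'\psi_{w_l}+b_l\bar w_l'\psi_{\bar w_l}+c_l(\eta)\chi_l\big).$$
Replace $w_l'$, $w_l$, $e_k$ by $i$, $E_l+i\eta$, $E_k$. The left side of (13) then becomes exactly $\tilde y_k/\eta=NE_k'(\eta)$. Each replacement costs $O(1/(\eta L))$, because
$$w_l'=i+O(1/L),\qquad |E_l(\eta)-E_l|+1/N=O(1/L),\qquad w_k-e_k=i\eta\,(1+O(1/L)).$$

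**(d) The Gaussian exponent.** Let $\mathcal G$ be $\mathcal G_0(h)$ with the infinite self-interactions removed:
$$\mathcal G(\eta,\tau)=\mathcal M(h)+\tfrac12\mathcal C(p_\eta,p_\eta)+\sum_k\mathcal C(p_\eta,q_{k,e_k})+\sum_{j<k}\mathcal C(q_{j,e_j},q_{k,e_k}).$$
By (2), $\partial_{e_k}\mathcal G=O(1/\eta)$. Since $E_k'(\eta)=O(1/L)$,
$$\begin{gathered}\mathcal G(\eta,\tau)=\mathcal G(\eta,0)+O(1/L),\\ \partial_\eta\mathcal G=\mathcal M(\partial_\eta p_\eta)+\mathcal C(\partial_\eta p_\eta,h)+O\big(1/(\eta L)\big).\end{gathered}\tag{14}$$

At $\tau=0$, expand $h=g_\eta+\sum_k(q_{k,e_k}-q_{k,w_k})$. By (2), the values of $\mathcal M$ on the differences, and all cross terms, are $O(\eta)$. What remains is
$$\mathcal G_0(g_\eta)+\sum_k\big[\tfrac12\mathcal C(q_{k,w_k},q_{k,w_k})-\mathcal C(q_{k,e_k},q_{k,w_k})\big].$$
With $r=\sqrt{4-E^2}$, we have
$$s(E+i\eta)=s(E+i0)\big(1-\eta/r+O(\eta^2)\big),\qquad 1-s(E+i0)^2=re^{i\arcsin(E/2)}.$$
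Put
$$A_k=-\frac{z_k^2-y_k^2}{2\beta}\log r_k-\frac{z_ky_k}\beta\arcsin\frac{E_k}2.$$
By (2), the two terms in the $k$th bracket are $A_k-\kappa_k\log(2\eta/r_k)$ and $2A_k-2\kappa_k\log(\eta/r_k)$, up to $O(\eta+N^{-1}\log N)$. Therefore
$$\mathcal G(\eta,0)=\mathcal G_0(g_\eta)+\sum_k\Big(\kappa_k\log\frac\eta{2r_k}-A_k\Big)+O\Big(\eta+\frac{\log N}N\Big).\tag{15}$$

### 4.2 The key estimate

For complex $z$, the expectation $\Phi$ can be smaller than $\mathbb E|W|$ by a large power of $L$. We therefore need errors measured against $\|\Phi\|$.

**Proposition 9.** For every integer $K\geq0$,
$$|\partial_\eta\Phi-\Phi\,\partial_\eta\mathcal G|\le\frac{C_K}{\eta L^{1/2}}\big(\|\Phi\|+L^{-K}\Phi^*\big).$$

*Proof.* **Step 1: weights.** Fix $\eta$. Put
$$\omega(w)=1+\frac{\eta+\min\big(1,\min_k|\operatorname{Re}w-E_k(\eta)|\big)}{|\operatorname{Im}w|}.$$
On the disc $|u-w|\le|\operatorname{Im}w|/2$ we have $\omega(u)\le2\omega(w)$. Also
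$$\frac1{N|\operatorname{Im}w|}\le\frac{\omega(w)}L,\qquad |R(w)|\ge|\operatorname{Im}(1/s(w))|\ge\frac c{\omega(w)}.\tag{16}$$
For the last inequality, note that $|\operatorname{Im}(1/s)|=|\operatorname{Im}w|+|\operatorname{Im}s|$. This is bounded below when $\operatorname{Re}w$ is near some $E_k$. Otherwise $|\operatorname{Im}w|\ge c/\omega(w)$.

By Lemma 4 and (16), $\omega(w)^{-2}|\operatorname{Im}w|\,Y(w)$ is subgaussian.

Suppose $H$ is holomorphic off $\mathbb R$ and $|H(u)|\le\omega(u)^Q/|\operatorname{Im}u|$. Then, for $j=0,1$,
$$|\partial_u^jH[w,u]|\le\frac{C\,\omega(w)^Q\omega(u)^Q}{|\operatorname{Im}w|\,|\operatorname{Im}u|^{1+j}}.\tag{17}$$
For $j=0$ this is immediate if $|w-u|\ge\frac14\max(|\operatorname{Im}w|,|\operatorname{Im}u|)$. Otherwise, apply Cauchy's estimate to $H'$ on the segment from $w$ to $u$. Cauchy's estimate in $u$ then gives the case $j=1$.

**Step 2: two recursions.** Define
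$$M(n,d,Q)=\sup\ \big|D^\alpha\langle Y(u_1)\cdots Y(u_l)\rangle\big|\prod_{j=1}^l\frac{|\operatorname{Im}u_j|}{\omega(u_j)^Q}.$$
The supremum is over $0\le l\le n$, $|\alpha|\le d$, $u_j\notin\mathbb R$ and $\tau\in[-1,1]^m$. This quantity is nonincreasing in $Q$. We claim that for all $n,d,Q$ there are $Q'$ and $C$ with
$$M(n+1,d,Q')\le C\,M(n,d+1,Q)+CL^{-1}M(n+2,d,Q),\tag{18}$$
$$M(n,d+1,Q')\le C\,M(n+2,d,Q).\tag{19}$$

Apply $D^\alpha$, $|\alpha|\le d$, to (5) with $P=Y(u_1)\cdots Y(u_l)$ and $l\le n$. The function $p_\eta$ does not depend on $\tau$. We have
$$\nabla_wY(u)=N\partial_us[w,u]+\partial_uY[w,u],\qquad \nu(\psi_w\ell_u')=Y[w,u],\qquad \nu(\psi_w\psi_u')=\partial_uY[w,u].$$
Multiply the equation by $|\operatorname{Im}w|\prod_j|\operatorname{Im}u_j|$. The following bounds hold up to fixed powers of $\omega(w)$ and the $\omega(u_j)$.

* By (3) and (16), $B(w)$, $v_{e_k}(\psi_w)$ and their $\tau$-derivatives are $O(1/|\operatorname{Im}w|)$. The corresponding terms are at most $CM(n,d,Q)$ and $CM(n,d+1,Q)$, respectively.
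* By (3) and Cauchy's estimate, $|\partial_us[w,u]|\le C/(|\operatorname{Im}w||\operatorname{Im}u|)$. These terms are at most $CM(n,d,Q)$.
* The terms containing $Y^2$, $Y'$, $Y/(w-e_k)$ or $\partial_{u_j}Y[w,u_j]$ have at most $n+2$ factors $Y$. By (17), they carry an extra factor $1/(N|\operatorname{Im}w|)$ or $1/(N|\operatorname{Im}u_j|)$. By (16), they are at most $CL^{-1}M(n+2,d,Q)$.
* The term $\nu(\psi_wp_\eta')$ obeys the same bound, again by (17). Indeed, the logarithms $\ell_u$ in $p_\eta$ have $|\operatorname{Im}u|\ge\eta$ and $\omega(u)\le3$. The measure $\sigma$ of $p_\eta$ satisfies $\int\omega(u)^Q|\operatorname{Im}u|^{-2}d|\sigma|\le C$, since $\omega(u)\le1+2/|\operatorname{Im}u|$.

In the last two items, (17) is applied to a multiple of $H(u)=D^{\alpha}\langle Y(u)P'\rangle$, where $P'$ is the product of the remaining factors. This proves (18).

For (19), use (5) at $w=w_1,\dots,w_m$ and solve for the $D_k\langle P\rangle$. At these points $\omega=2$ and $|R|\asymp1$. The matrix $(\eta/(w_l-e_k))_{l,k}$ has bounded entries with bounded $\tau$-derivatives. By Cauchy's determinant formula, its determinant has modulus
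$$\prod_k\frac\eta{|w_k-e_k|}\prod_{k<l}\frac{|w_k-w_l||e_k-e_l|}{|w_k-e_l||w_l-e_k|}\ge c.$$
Its inverse is therefore bounded, with bounded $\tau$-derivatives. All other terms of (5) were bounded above using only $M(n+2,d,Q)$. This proves (19).

**Step 3: induction.** We claim that for all $K,n,d$ there are $Q$ and $C$ with
$$M(n,d,Q)\le CL^{1/2}\big(\|\Phi\|+L^{-K}\Phi^*\big).\tag{20}$$
By (10) and Step 1, $M(n,0,2)\le CL^{1/2}\Phi^*$. Iterating (19) gives
$$M(n,d,Q)\le CL^{1/2}\Phi^*\tag{21}$$
for some $Q=Q(n,d)$. This proves (20) for $K=0$.

Next take $n=0$ and any $K\geq1$. The case $d=0$ is trivial. For $1\le d<d'$ and $0<\varepsilon\le1$, Taylor's formula on subcubes of side $\varepsilon$ gives the interpolation inequality
$$\|\Phi\|_{C^d}\le C\big(\varepsilon^{-d}\|\Phi\|+\varepsilon^{d'-d}\|\Phi\|_{C^{d'}}\big)\quad\text{on }[-1,1]^m.$$
Take $\varepsilon=L^{-1/(2d)}$ and $d'=d+2dK$, and use (21). This proves (20) for $n=0$.

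Finally, (18) deduces the case $(K,n+1)$ from the cases $(K,n)$ and $(K-1,n+2)$, each taken for all $d$. Induction on $K$, and within it on $n$, proves (20).

**Step 4: conclusion.** Take $P=1$ in (5). If $\omega(w)\le3$, Step 2 and (20) give
$$\Big|\langle Y(w)\rangle-B(w)\Phi+\sum_kv_{e_k}(\psi_w)D_k\Phi\Big|\le\frac C{\eta L^{1/2}}\big(\|\Phi\|+L^{-K}\Phi^*\big).$$
The function $\partial_\eta p_\eta$ is a bounded linear combination of such $\psi_w$. By the chain rule,
$$\partial_\eta\Phi=\langle\nu(\partial_\eta p_\eta)\rangle+\sum_kNE_k'(\eta)D_k\Phi.$$
By (13), the total coefficient of $D_k\Phi$ is $O(1/(\eta L))$, and (20) bounds $D_k\Phi$. By (14), the coefficient of $\Phi$ is $\partial_\eta\mathcal G+O(1/(\eta L))$. The proposition follows. ∎

## 5. Proofs of the main results

**Proof of Theorem 1.** For local uniformity, it suffices to let $(E,z,y)$ depend on $N$ and converge to a point of the parameter domain. In limits below, the parameters denote their limiting values.

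Put $\kappa_*=\sum_k\kappa_k$ and
$$\Psi(\eta,\tau)=N^{-\kappa_*}e^{-\mathcal G(\eta,\tau)}\Phi(\eta,\tau).$$
By (14) and (15), $|N^{\kappa_*}e^{\mathcal G}|\asymp L^{\operatorname{Re}\kappa_*}$. By (10), $\|\Psi\|\le C$ at $\eta=1/N$.

First suppose that $z$ and $f$ are real. Then $\kappa_*\ge0$ and $\Phi^*=1+\|\Phi\|$. Proposition 9 gives
$$|\partial_\eta\Psi|\le C\eta^{-1}(N\eta)^{-1/2}\,(1+\|\Psi\|).\tag{22}$$
Since $\int_{1/N}^1\eta^{-1}(N\eta)^{-1/2}d\eta\le2$, Grönwall's inequality gives $\|\Psi\|\le C$ for all $\eta$.

For complex $z$ and $f$, the real case and property (a) give $\Phi^*\le CL^{K_0}$ for some $K_0$. Take $K\ge K_0+|\kappa_*|$ in Proposition 9. Then (22) holds again, and so does $\|\Psi\|\le C$. Integrating (22) gives
$$|\Psi(1,0)-\Psi(L/N,0)|\le CL^{-1/2}\qquad(1\le L\le N).\tag{23}$$

Now fix $L$, take $\eta=L/N$ and $\tau=0$, and let $N\to\infty$. Then $e_k\to E_k$. By Lemma 4, $\nu(g_\eta)-\nu(g_0)\to0$ in probability, where $g_0$ is built from the limiting parameters. Lemmas 6 and 8, fact (J), and the uniform integrability in (10) give
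$$\Phi(L/N,0)\longrightarrow e^{\mathcal G_0(g_0)}\prod_k\Theta(r_kL;z_k,y_k).$$
Write $\vartheta(L;z,y)=(L/2)^{-\kappa}\Theta(L;z,y)$. By (15),
$$\Psi(L/N,0)\longrightarrow\prod_k\vartheta(r_kL;z_k,y_k)\,r_k^{2\kappa_k}e^{A_k}.\tag{24}$$

With $m=1$, (23) and (24) show that $\vartheta(L;z,y)$ is Cauchy as $L\to\infty$, locally uniformly on $\operatorname{Re}z>-1$. Its limit is therefore holomorphic in $z$. By Lemma 7 the limit equals $C_\beta(z,y)$ for real $z$, and hence for all $z$.

For general $m$, (23) and (24) now give
$$\Phi(1,0)\sim e^{\mathcal G(1,0)}\prod_kC_\beta(z_k,y_k)\,(Nr_k^2)^{\kappa_k}e^{A_k}.$$
By (2), $\mathcal M(q_k)=\gamma\big(z_k\log r_k+y_k\arcsin(E_k/2)\big)$. Inserting this, $p_1=f$, and the value of $A_k$ gives the stated formula. ∎

**Proof of Corollary 2.** Take $f=0$ and $y=0$. We have $\int\log|E-x|\,d\mu(x)=E^2/4-1/2$. By (2), $\mathcal C(q_j,q_k)=-\beta^{-1}z_jz_k\log|E_j-E_k|$. This gives the stated convergence.

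Item 1 is the conclusion of [FMN, Theorem 4.2.1], whose hypothesis is mod-Gaussian convergence on a strip with a limit that does not vanish on the real axis.

For item 2, Cauchy's estimate gives $e^{t_Nx^2/2}\,\mathbb Ee^{ixX_N}=1+O(|x|)$ for $|x|\le\frac12$, uniformly in $N$. Apply Esseen's smoothing inequality to $X_N/\sqrt{t_N}$ with cutoff $\sqrt{t_N}/2$.

For item 3, let $\varphi$ be continuous and integrable, with compactly supported Fourier transform. Fourier inversion and locally uniform convergence on the imaginary axis give $\sqrt{2\pi t_N}\,\mathbb E\varphi(X_N)\to\int\varphi$. The Beurling–Selberg functions place $\mathbf 1_I$ between two such functions with arbitrarily close integrals. ∎
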